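# The Dantzig–Fulkerson–Johnson cutting-plane method is not polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the classical cutting-plane method for the subtour relaxation of the traveling salesman problem can take $2^{\Omega(n^{1/3})}$ rounds on metric instances. The bound holds when all cuts are kept, for every choice of LP optima and of most violated cuts. We also prove a $2^{\Omega(n)}$ bound for the cutting-plane method for perfect matching with odd-component separation. Both proofs use a binary counter that resembles the recursion of De Loera, Haddock and Rademacher, which forces Wolfe's algorithm to solve a smaller instance twice. As a by-product, we show that the Fujishige–Wolfe algorithm is exponential on minimum cut problems.

## 1. Introduction

The *subtour LP* on a complete graph with vertex set $V$ is
$$\min c^Tx:\qquad x(\delta(v))=2\ \ (v\in V),\qquad 0\le x\le1,\qquad x(\delta(S))\ge2\ \ (\emptyset\ne S\subsetneq V).$$
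Since Dantzig, Fulkerson and Johnson [1], it has been solved by the following method.

> **Cut loop.** Start with the degree equations and bounds. In each round, compute an optimal solution $x$ of the current relaxation. If every cut has $x$-value at least 2, stop. Otherwise add the subtour constraints of any nonempty family of minimum cuts.

This includes the familiar rule that adds one constraint per component when the support of $x$ is disconnected, and a minimum cut otherwise. We ask whether the number of rounds is polynomial.

### Previous results

The subtour LP is solvable in polynomial time by the ellipsoid method. For the cut loop, I know of neither a polynomial upper bound nor a superpolynomial lower bound. Chandrasekaran, Végh and Vempala [2] pointed out the lack of polynomial bounds for cutting-plane methods, even for specific problems and separation procedures. Dadush, Hojny, Huiberts and Weltge [3] likewise note that the standard loop has no general quantitative guarantee.

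Known negative results do not answer the question. The exponential example for Kelley's method [4, §3.3.2] uses a specially designed nonpolyhedral function. Extension complexity bounds [5, 6] concern all objectives at once, whereas a single objective needs only polynomially many constraints.

For perfect matching, Padberg and Rao [7] proposed the analogous loop. It starts from $x(\delta(v))=1$, $x\ge0$, and adds blossom inequalities $x(\delta(S))\ge1$ for odd sets $S$. The simplest separation step used in implementations such as [8] takes odd components of the support. The best known result is that of [2]: a *modified* method, which retains and enlarges cuts using special dual solutions, needs $O(n\log n)$ rounds. That result does not cover the unmodified method.

### New results

**Theorem 1.** For every $m\ge4$ there is a metric TSP instance, with $n=O(m^3)$ cities and integer distances of $O(n^2\log n)$ bits, on which every execution of the cut loop takes at least $2^{m-2}$ rounds. In $2^{m-2}$ consecutive rounds, the LP optimum is unique and its support has exactly two components.

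Thus no choice of LP solver or tie-breaking rule, deterministic or randomized, makes the loop polynomial.

**Theorem 2.** Consider any cutting-plane method for perfect matching that, whenever the support has odd components, adds the blossom inequalities of one or more of them and nothing else. For every $m\ge1$, it takes at least $2^m$ rounds on a planar graph with $8m+2$ vertices, maximum degree 3, and nonnegative integer costs at most $2^{m+2}$. The optima in these rounds are unique and half-integral.

De Loera, Haddock and Rademacher [9] proved Wolfe's minimum-norm-point algorithm exponential under the minnorm rule. Disser and Mosis [10] recently did so under Wolfe's own rule. Neither result covers submodular base polytopes, where a pseudopolynomial upper bound is known [11]. Our construction also settles this case, which was raised in [9].

**Theorem 3.** For every $m\ge4$ there is an $s$–$t$ cut function on $2m+6$ nonterminal vertices, with capacities of $\operatorname{poly}(m)$ bits, on which the Fujishige–Wolfe algorithm performs at least $2^m$ major cycles from a suitable starting vertex. In these cycles, the inserted and deleted vertices are uniquely determined.

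**Scope.** Theorem 1 does not cover codes that also add less violated cuts or other classes of inequalities. Theorem 2 concerns odd components, not every choice among minimum odd cuts.

**The idea.** We use a binary counter, which resembles the recursion in [9]. There, new points let the algorithm solve a smaller instance, then expel that solution and force the whole run to repeat. Such doubling goes back to Klee and Minty. The difficulty here is that the cut loop never forgets a constraint. We therefore make every cut of the first run contain an expensive new variable. Once that variable becomes positive, it satisfies all those cuts, and the smaller instance starts over.

## 2. The counter

Write $y(Z)=\sum_{j\in Z}y_j$. For $0\le N<2^m$, let $Z_N\subseteq[m]$ be the set of positions where the binary expansion of $N$ has a zero. Position 1 is the least significant.

The list $Z_0,Z_1,\dots$ has the recursive form just described. It is the list for $m-1$ with $m$ added to every set, followed by the list for $m-1$ again.

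For fixed $N$ and $k\in[m]\setminus Z_N$, put
$$B_k=\{k\}\cup\{l\in Z_N:l>k\}.$$

**Lemma 4.**

- (a) Each $B_k$ equals $Z_i$ for some $i<N$.
- (b) Each $Z_i$ with $i<N$ contains some $B_k$.
- (c) We have $\sum_j2^jy_j-\sum_{k\notin Z_N}2^k\,y(B_k)=\sum_{l\in Z_N}c_ly_l$ with all $c_l\ge2$.

*Proof.* For (a), obtain $i$ from $N$ by clearing bit $k$ and setting all lower bits. For (b), let $k$ be the highest position where $i$ and $N$ differ. For (c), an index $k\notin Z_N$ lies only in $B_k$, so its coefficient cancels. For $l\in Z_N$ we get $c_l\ge2^l-\sum_{k=1}^{l-1}2^k=2$. ∎

The inequalities $y(B_k)\ge1$ are the familiar cover inequalities of a superincreasing knapsack; see [12].

## 3. Perfect matching: proof of Theorem 2

Take an odd cycle $o,a_1,b_1,\dots,a_m,b_m$. For each $j$, add a path $a_j,a_j',b_j',b_j$ whose first and last edges cost $2^j$. Take two copies of this graph and join their vertices $o$ by a bridge of cost $2^{m+2}$. All other edges cost zero. The graph has a perfect matching.

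Let $\beta$ be the value of the bridge, and in one copy put $\theta_j=2x(a_ja_j')$. The incidence matrix of an odd cycle is nonsingular, so the degree equations determine all other values:
$$x(b_jb_j')=\tfrac{\theta_j}2,\qquad x(a_j'b_j')=1-\tfrac{\theta_j}2,\qquad x(a_jb_j)=\tfrac{1+\beta-\theta_j}2 .$$
The remaining cycle edges have value $(1-\beta)/2$. The copy costs $\sum_j2^j\theta_j$.

Let $W_Z$ consist of the cycle and the vertices $a_j',b_j'$ with $j\notin Z$. Its blossom inequality is $\beta+\theta(Z)\ge1$.

Suppose the first copy has these inequalities for $Z_0,\dots,Z_{N-1}$ and the second for $Z_0,\dots,Z_{N'-1}$, where $N,N'<2^m$. We claim that the unique optimum has $\beta=0$, with the two vectors $\theta$ equal to the binary expansions of $N$ and $N'$.

This point is feasible by Lemma 4(b), and the inequalities for the sets $B_k$ are present and tight. In each copy, subtract $2^k$ times the slack for $B_k$ from the objective, for every $k$. By Lemma 4(c), what remains is a constant plus a positive combination of $\beta$ and the variables $\theta_l$ at zero bits. Indeed, the coefficient of $\beta$ is at least $2^{m+2}-2(2^{m+1}-2)>0$. This proves optimality and uniqueness.

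The support of this point consists of isolated edges and two odd cycles, on $W_{Z_N}$ in the first copy and $W_{Z_{N'}}$ in the second. Each round therefore increases $N$, $N'$, or both by one. Starting from $N=N'=0$, at least $2^m$ rounds occur. ∎

## 4. The subtour LP: proof of Theorem 1

For the TSP, every component gives a violated constraint, so zero bits cannot be left isolated. We attach them to a common component by edges of tiny positive value. Chains of halving constraints produce these values. An initial phase forces the loop to add all the chain constraints.

### 4.1 An auxiliary program

Let $R=3m$ and $\varepsilon=2^{-R}$. Let $\mathcal A$ be the set of two-element subsets of $[m]$, and let $\mathcal A^*=\mathcal A\cup\{*\}$. The variables, all in $[0,1]$, are
$$\nu,\qquad y_j\ \ (j\in[m]),\qquad w_{A,r}\ \ (A\in\mathcal A^*,\ 1\le r\le R).$$
For $A\in\mathcal A$, write $u_A=w_{A,R}$ and $d_A=m\,y(A)$. Put $d_*=\nu$. We name the following constraints.

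| Name | Constraint | Range |
|---|---|---|
| $(A,0)$ | $d_A+2w_{A,1}\ge1$ | $A\in\mathcal A^*$ |
| $(A,r)$ | $2w_{A,r+1}-w_{A,r}\ge0$ | $A\in\mathcal A^*$, $1\le r<R$ |
| union | $\sum_{A\in U}(d_A+2w_{A,1})\ge1$ | $U\subseteq\mathcal A^*$, $\lvert U\rvert\ge2$ |
| trigger | $-w_{*,R}\ge0$ | |
| $C(Z)$ | $(\lvert Z\rvert-1)\,y(Z)+\sum_{A\in\mathcal A,\,A\not\subseteq Z}u_A\ge1$ | $Z\subseteq[m]$ |

The first two rows are the *chain constraints*. They imply the union constraints. The objective to be minimized is
$$\Phi=\nu+\sum_j2^jy_j+\sum_{A\in\mathcal A^*}\Big(2^mw_{A,R}+4^{-m}\sum_{r<R}w_{A,r}\Big).$$
Let $h$ be the value of the bracket at $w_{A,r}=2^{-r}$. Then $h\le2\cdot4^{-m}$, and
$$hm^2\le1,\qquad \varepsilon m^2\le\frac1{m+1}.\tag{1}$$

### 4.2 The graph

**Proposition 5.** There is a simple graph $G$ with $O(m^3)$ vertices on which the solutions $x$ of the degree equations and bounds are in affine bijection with the cube of the above variables. Each variable is the value of some edge, and the following hold.

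- **(G1)** Each chain, union and trigger constraint is the subtour constraint of some set $S$, and its slack is $\frac12x(\delta(S))-1$.
- **(G2)** If $y=0$, $\nu=0$ and all $w_{A,r}\le\frac12$, then every minimum cut of value less than 2 is one of the cuts in (G1).
- **(G3)** For each $Z\subseteq[m]$ there is a set $S_Z$ whose subtour constraint is $C(Z)$ when $\nu=1$.
- **(G4)** Suppose $\nu=1$, all other variables are at most $\frac12$, and the chain constraints hold. Suppose also that $y_j=0$ exactly for $j\in Z$, and $u_A>0$ exactly for $A\subseteq Z$. Then the components of the support are $S_Z$ and its complement.

*Proof.* We build a 2-factor $F$ and, for each variable $v$, a *switch*. A switch is a cycle that alternates between edges of $F$, called *slots*, and edges outside $F$, called *links*. Different switches are vertex-disjoint. The other edges of $F$ are *fixed*. Let $F_v$ be the 2-factor obtained from $F$ by replacing the slots of $v$ with its links.

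**Step 1: the skeleton.** Let $F$ consist of one long cycle and a separate triangle $P_{A,0}$ for each $A\in\mathcal A^*$. Partition the vertices of the long cycle into paths $T$ and $Q_A$, for $A\in\mathcal A^*$.

In the interior of $Q_A$, choose disjoint three-vertex subpaths $P_{A,r}$ for $1\le r<R$. In $Q_*$ choose one more, $P_{*,R}$. Call all sets $P_{A,r}$ with $r\ge0$ *pockets*. Let $H_A$ be $Q_A$ without its pockets. The *regions* are $T$, the sets $H_A$, and the pockets.

Paths of length $O(m)$ leave room for the following disjoint switches, with a fixed edge remaining inside every region.

- For $\nu$, the slots are the edges between consecutive paths of the partition. The links join the two ends of each path. The link joining the ends of $Q_*$ is called *free*.
- Suppose $r\ge1$ and the pocket $P_{A,r}$ exists. Let its ends be $\alpha,\omega$, with outside neighbors $\alpha',\omega'$. Give $w_{A,r}$ the slots $\alpha\alpha',\omega\omega'$ and the links $\alpha\omega,\alpha'\omega'$. The link $\alpha'\omega'$ is free. In $F_{w_{A,r}}$, this pocket is split off from the long cycle.
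- For $y_j$, choose a subpath $\alpha',\alpha,\cdot,\omega,\omega'$ inside $H_*$. For $u_A$ with $A\in\mathcal A$, choose one inside $H_A$. Use the slots $\alpha\alpha',\omega\omega'$ and the links $\alpha'\omega,\alpha\omega'$, the first being free. This exchange keeps the long cycle in one piece.

**Step 2: detours.** To *detour* a link $pq$ of $v$ through a region, choose a fixed edge $cd$ inside that region. Replace it in $F$ by a path $c,a,b,d$, where $a,b$ are new vertices of the region. Declare $ab$ a slot of $v$. Replace $pq$ either by the links $pa,bq$ or by the links $pb,aq$.

In $F$, and in $F_{v'}$ for $v'\ne v$, this only subdivides an edge. In $F_v$ it is a 2-opt exchange of $pq$ and $cd$. If these edges lie on different cycles, either choice merges the cycles. If they lie on the same cycle, one choice keeps it in one piece, and we make that choice. So a detour never splits a cycle.

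By successive detours, make the free link of each variable follow the route below. Each step of a route is one link.

- $\nu$: the route is $H_*,P_{*,0},H_*$.
- $w_{A,r}$: the route is $H_A,P_{A,r-1},H_A,P_{A,r-1},H_A$. If $r=R$ and $A\in\mathcal A$, it continues with $T,H_A$.
- $y_j$: start in $H_*$. For each pair $A\ni j$, go to $H_A$, make $m$ round trips to $P_{A,0}$, and return to $H_*$.

The result has two properties:

1. No edge joins two different pockets.
2. In $F$, and in $F_v$ for each $w$-variable $v$, all cycles but one have a pocket as their vertex set.

**Step 3: rigidity.** Every fixed edge lies inside a region. Subdivide it by a new vertex of that region. This gives the simple graph $G$, with $O(m)$ vertices per element of $\mathcal A^*$.

The vertices of degree two force $x=1$ on all fixed edges. Every switch vertex meets one fixed edge, one slot and one link. Hence all links of a switch have a common value $v\in[0,1]$, and its slots have value $1-v$. There are no other restrictions, which gives the bijection.

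**Proof of (G1).** Counting boundary edges gives
$$x(\delta(P_{A,0}))=2d_A+4w_{A,1},\qquad x(\delta(P_{*,R}))=2-2w_{*,R},$$
$$x(\delta(P_{A,r}))=2-2w_{A,r}+4w_{A,r+1}\quad(1\le r<R).$$
By property 1, cut values add over unions of pockets. Unions of the pockets $P_{A,0}$ give the union constraints.

**Proof of (G2).** Let $\delta(S)$ be a minimum cut of value less than 2. A switch crosses it an even number of times. Since every variable $v$ is at most $\frac12$, a switch with a slot in the cut contributes at least $(1-v)+v=1$. So at most one switch has a slot in the cut. Call its variable $v$, choosing $v$ arbitrarily if there is none.

Setting the other variables to zero cannot increase the cut. Therefore
$$2>x(\delta(S))\ge(1-v)\,|F\cap\delta(S)|+v\,|F_v\cap\delta(S)|.$$
Both cardinalities are even. Thus either $F$ avoids the cut, or $v>0$ and $F_v$ avoids it. In the second case $v$ is a $w$-variable. By property 2, one side of the cut is a union of pockets.

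A pocket with $r\ge1$ has positive cut value. If it occurred in the union together with another pocket, removing it would give a smaller cut. So the union is a single pocket or consists of pockets $P_{A,0}$.

**Proof of (G3) and (G4).** Put $K_A=Q_A\cup P_{A,0}$ and
$$S_Z=T\cup\bigcup_{A\in\mathcal A,\ A\subseteq Z}K_A .$$
When $\nu=1$, the slots of $\nu$ vanish. The only other edges between the sets $T$ and $K_A$ ($A\in\mathcal A^*$) are the following, for each $A\in\mathcal A$:

- two links of value $y_j$ between $K_A$ and $K_*$, for each $j\in A$;
- two links of value $u_A$ between $K_A$ and $T$.

Hence $\frac12x(\delta(S_Z))=\sum_{A\subseteq Z}y(A)+\sum_{A\not\subseteq Z}u_A$, which is the left side of $C(Z)$.

Under the hypotheses of (G4), all edges along the paths $T$ and $Q_A$ are positive. Each cycle $P_{A,0}$ has at most one zero edge, and constraint $(A,0)$ attaches it to $Q_A$. So $T$ and all sets $K_A$ are connected in the support. For $A\in\mathcal A$, the set $K_A$ is attached only to $T$ if $A\subseteq Z$, and only to $K_*$ otherwise. ∎

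### 4.3 The initial phase

Run the cut loop on $G$ with objective $\Phi$.

**Lemma 6.** If a relaxation contains only chain and union constraints, then every optimal solution has $y=0$, $\nu=0$ and $w_{A,r}\le2^{-r}$.

*Proof.* Take a feasible point. First add $2^{-r}d_A$ to each $w_{A,r}$, and then set $y$ and $\nu$ to zero. This preserves the left side of every chain and union constraint. The objective changes by
$$(h-1)\nu+\sum_j\big(hm(m-1)-2^j\big)y_j,$$
which by (1) is negative unless $y$ and $\nu$ were already zero.

Next replace each $w_{A,r}$ by $\min(w_{A,r},2^{-r})$. This keeps every chain or union constraint that held, and restores the upper bounds. It lowers the objective if it changes anything. Hence neither operation can change an optimal solution. ∎

**Lemma 7.** Every execution adds the trigger. At the end of that round, the relaxation consists of the trigger, all chain constraints, and possibly some union constraints.

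*Proof.* By Lemma 6, (G2) and induction, earlier rounds add only chain and union constraints. The loop cannot stop in such a round: its solution has $\nu=0$, whereas the trigger and the chain constraints for $*$ together force $\nu=1$. There are finitely many cuts, so the trigger is eventually added.

In that round the trigger is a minimum cut, and its slack is $-w_{*,R}\ge-\varepsilon$. By (G1), every chain constraint has slack at least $-\varepsilon$. In particular $2w_{A,1}\ge1-\varepsilon$ for all $A$, so all union constraints hold strictly.

For $0\le r<R$, slightly lowering a positive variable $w_{A,r+1}$ reduces the objective and can violate only $(A,r)$. By optimality,
$$w_{A,r+1}>0\quad\Longrightarrow\quad(A,r)\text{ is already in the relaxation}.$$
Thus $(A,0)$ is present and $w_{A,1}=\frac12$. If $w_{A,r}=2^{-r}$ with $r<R$, then $2w_{A,r+1}\ge2^{-r}-\varepsilon>0$. So $(A,r)$ is present and $w_{A,r+1}=2^{-r-1}$.

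By induction all chain constraints are present. By (G2), only the trigger is added in this round. ∎

From now on $\nu=1$ and all $w_{*,r}=0$ are forced, and the union constraints are redundant.

### 4.4 The counting phase

**Lemma 8.** Let $0\le N<2^{m-2}$ and $Z=Z_N$. The relaxation given by the chain constraints, the trigger and $C(Z_0),\dots,C(Z_{N-1})$ has a unique optimum. This optimum satisfies the hypotheses of (G4) for $Z$.

*Proof.* Here $A$ ranges over $\mathcal A$. Since $m-1,m\in Z$, we have $\beta_k:=|B_k|-1\in[2,m-1]$ for each $k\notin Z$. Let $n_k\le m^2$ count the pairs $A\subseteq Z$ with $A\not\subseteq B_k$. Our candidate is
$$w_{A,r}=\begin{cases}2^{-r}&A\subseteq Z,\\0&A\not\subseteq Z,\end{cases}\qquad y_k=\begin{cases}0&k\in Z,\\(1-\varepsilon n_k)/\beta_k&k\notin Z.\end{cases}$$

*Feasibility.* For $k\notin Z$, (1) gives
$$(\beta_k+1)\,y_k\ge\Big(1+\frac1m\Big)(1-\varepsilon m^2)\ge1.\tag{2}$$
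Hence $1/m\le y_k\le1/2$. So $d_A\ge1$ whenever $A\not\subseteq Z$, and all chain constraints hold. The hypotheses of (G4) also hold.

Each $C(B_k)$ is present by Lemma 4(a), and it is tight. By Lemma 4(b), every other $Z_i$ with $i<N$ strictly contains some $B_k$. Then $C(Z_i)$ follows from (2).

*Optimality.* Take any feasible point, and let $\sigma_k\ge0$ be the slack of $C(B_k)$. Lemma 4(c) gives the identity
$$\Phi=\text{const}+\sum_{k\notin Z}\frac{2^k}{\beta_k}\sigma_k+\sum_{l\in Z}c_ly_l+\sum_A\Psi_A,\qquad c_l\ge2.$$
Here $\Psi_A$ is the bracket for $A$ in $\Phi$, with the coefficient of $u_A$ reduced by at most $\sum_{k\le m-2}2^k<2^m$. So all coefficients of $\Psi_A$ are positive.

Let $h_A\le h$ be the value of $\Psi_A$ at $w_{A,r}=2^{-r}$. The chain constraints give $w_{A,r}\ge2^{-r}(1-d_A)$, and hence $\Psi_A\ge h_A-hd_A$. By (1), $\sum_{A\subseteq Z}hd_A\le y(Z)$. Writing $\Phi^*$ for the value of the candidate, we obtain
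$$\Phi\ge\Phi^*+\sum_{k\notin Z}\frac{2^k}{\beta_k}\sigma_k+y(Z)+\sum_{A\not\subseteq Z}\Psi_A.$$
So the candidate is optimal.

*Uniqueness.* If $\Phi=\Phi^*$, then all $\sigma_k$ vanish, $y(Z)=0$, and $w_{A,r}=0$ for $A\not\subseteq Z$. For $A\subseteq Z$ we then have $w_{A,r}\ge2^{-r}$, and the identity forces equality. Finally, $\sigma_k=0$ determines $y_k$. ∎

By (G4), the unique minimum cut at this optimum is $\delta(S_{Z_N})$. By (G3), the loop must add exactly $C(Z_N)$. Starting from Lemma 7, it therefore passes through $N=0,1,\dots,2^{m-2}-1$.

### 4.5 Metric distances

Scale $\Phi$ by $4^m$, and put the resulting integer cost of each variable on one of its links. Give the other edges of $G$ cost zero. Let $C$ be the sum of these costs and let $E=\binom n2$. Give every non-edge of $G$ cost $M=E!\,C+1$.

By Cramer's rule, every positive coordinate of a vertex of any relaxation is at least $1/E!$. A vertex that uses a non-edge therefore costs more than $C$. Each relaxation analyzed above has a feasible point supported on $G$, of cost at most $C$. In the initial phase one may take $y=0$, $\nu=0$, $w_{A,r}=2^{-r}$. So all optima of these relaxations are supported on $G$, and the analysis holds on the complete graph.

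Finally, add $M$ to every edge cost. By the degree equations this changes the objective by a constant. All distances now lie in $[M,2M]$, so they are metric and have $O(n^2\log n)$ bits. This proves Theorem 1. ∎

## 5. Fujishige–Wolfe: proof of Theorem 3

Wolfe's algorithm [13] projects a point $p$ onto a polytope. It maintains a *corral*: an affinely independent set of vertices such that the projection $x$ of $p$ onto its affine hull has positive barycentric coordinates.

A major cycle inserts a vertex maximizing the inner product with $r=p-x$. While the set is not a corral, $x$ moves toward the new affine projection until a barycentric coordinate vanishes, and that vertex is deleted. The Fujishige–Wolfe algorithm applies this to the origin and a submodular base polytope.

Notation other than $Z_N$ and $B_k$ is local to this section.

### 5.1 The instance

Use coordinates $0,1,\dots,m,b,a$, where $b=m+1$ and $a=m+2$. For small $\tau>0$, take the zonotope $\sum_g[0,g]$ with generators

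- $e_1,\dots,e_m$, $e_b/3$ and $e_a/3$;
- $\tau(e_a+e_b)$, $\tau(e_a+e_1)$ and $\tau(e_b+e_1)$;
- $\tau^2(e_j+e_k)$ for $1\le j<k\le m$, and $\tau^2e_0$.

Let $w_i=1$ for $1\le i\le m$ and $w_a=w_b=\frac13$. Put $t_i=(10a)^{i-a-1}$, $p_i=w_it_i$ for $i\ge1$, and $p_0=1$. Start at the vertex $0$.

We will see that $r\cdot g\ne0$ for all generators throughout. The inserted vertex is then the sum of the generators with $r\cdot g>0$. Always $r_0>0$. Flattening one coordinate to make Wolfe's steps imitate simplex pivots is also the device of [10].

To obtain a cut function, take nodes $i^+,i^-$ for each coordinate. A generator $ce_i$ becomes an arc $i^+\to i^-$ of capacity $c$. A generator $c(e_i+e_k)$ becomes arcs $i^+\to k^-$ and $k^+\to i^-$ of capacity $c$. Subtract the modular function $(p,-p)$, which terminal arcs realize up to an additive constant.

The base polytope is the sum of the segments $c[0,e_u-e_v]$ over the arcs $u\to v$, shifted by $(-p,p)$. At the point $(-r,r)$, linear minimization selects exactly the arcs of generators with $r\cdot g>0$. Hence the similarity $x\mapsto(x-p,\,p-x)$ maps our run to the Fujishige–Wolfe run.

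All limits below are for fixed $m$ and $\tau\to0$. Each of the finitely many signs we use belongs to a rational function of $\tau$. By Cramer's rule, its degree and coefficient lengths are uniformly polynomial in $m$. By Cauchy's root bound, one value $\tau=2^{-\operatorname{poly}(m)}$ works for all of them.

Say that a vertex has *type* $j$ if it tends to $\sum_{i\in I}w_ie_i$ for a set $I$ with $\min I=j$. Given one vertex of each type $1,\dots,a$, write $(p_1,\dots,p_a)$ as a linear combination of their limits. Forward substitution shows that the coefficients satisfy
$$0<t_j-\sum_{i<j}t_i\le\lambda_j\le t_j,\qquad\sum_j\lambda_j<1.\tag{3}$$
So these vertices, together with $0$, form a corral.

### 5.2 The first $m+2$ cycles

The first vertex inserted is the sum $v_1$ of all generators. We claim that the next ones are $v_a,v_b,v_m,\dots,v_2$, with no deletions. Up to $O(\tau^2)$, they are
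$$v_a=\tfrac13e_a+\tau(2e_a+e_b+e_1),\qquad v_b=\tfrac13e_b+\tau(2e_b+e_a+e_1),$$
$$v_j=e_j+(\tfrac13+\tau)(e_a+e_b)\quad(2\le j\le m).$$

Suppose the current set is $\{0,v_1\}\cup\{v_k:k>j\}$ with $j\ge2$. In the limit, $r_i=0$ for $i>j$, and
$$r_i=w_i(t_i-\mu)\quad(1\le i\le j),\qquad\mu=\frac{\sum_{i=1}^jw_i^2t_i}{\sum_{i=1}^jw_i^2}\in(t_{j-1},t_j).$$
The coefficient of $v_1$ tends to $\mu$, and the other coefficients obey the bounds in (3). So the set is a corral.

In the limit $r_j>0$, and $r_i<0$ for $1\le i<j$. Since $\sum_{i=1}^jw_ir_i=0$ there, also $r_j+r_i>0$ when $j\ge3$. The remaining signs follow from $r\cdot v_k=0$.

- If $j=b$, then $r_a=-3\tau(r_b+r_1)+O(\tau^2)<0$.
- If $j\le m$, then $r_a$ and $r_b$ both equal $-3\tau r_1+O(\tau^2)>0$. Also $r_k=2\tau r_1+O(\tau^2)<0$ for $j<k\le m$.
- If $j=2$, then $r\cdot v_1=0$ also gives $r_1+r_2=-2\tau(m-2)r_1+O(\tau^2)>0$.

These signs select the claimed vertex $v_j$.

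### 5.3 The counter

The corral now consists of $0$ and one vertex $v_j$ of each type. Put
$$\gamma(Z)=\frac1{1+\tau^2(|Z|-1)},\qquad u(Z)=\tau^2e_0+\frac1{\gamma(Z)}\sum_{j\in Z}e_j.$$
We show by induction that, for $N=1,\dots,2^m-2$, the next cycle inserts $u(Z_N)$ in place of the vertex of type $\min Z_N$.

**Insertion.** Let $Z=Z_N$, and put $y_i=-r_i/(\tau^2r_0)$ for $i\ge1$. Every nonzero corral vertex $v$ satisfies $\sum_{i\ge1}v(i)y_i=1$. For $v=u(B)$ this reads $y(B)=\gamma(B)$. The limiting system is triangular, so $y$ converges, and $y_a,y_b\to3$.

For $j\le m$, the current vertex of type $j$ is $u(Z_i)$ for the last $1\le i<N$ with $\min Z_i=j$. If there is no such $i$, it is the original vertex. For $N\ge3$ this gives three cases.

- If $j\in Z$ lies above all one-bits, its vertex is original, and $y_j\to-1$.
- If $k\notin Z$, its vertex is $u(B_k)$, and $y_k=\gamma(B_k)-\sum_{l\in Z,\,l>k}y_l$.
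- If $j\in Z$ and $k$ is the lowest one-bit above $j$, its vertex is $u(B_k\cup\{j\})$. Hence $y_j=\gamma(B_k\cup\{j\})-\gamma(B_k)\in(-\tau^2,0)$.

For $N\le2$, the only exception is that $v_1$ is still original. For $N=1$ this gives $y_1\to m-2$. For $N=2$ it gives $y_1\to-2$, while $y_2\to m-1$.

Since $m\ge4$, in every case $y_j<0$ and $y_j+y_k>0$ for $j\in Z$ and $k\in[m]\setminus Z$. Also $y_a+y_1>0$ and $y_b+y_1>0$. The selected generators are therefore $\tau^2e_0$, the $e_j$ with $j\in Z$, and the pair generators inside $Z$. Their sum is $u(Z)$.

**Deletion.** As $r\cdot u(Z)>0$, the corral and $u(Z)$ span a full-dimensional simplex. The point $x$ moves into it toward $p$, which lies outside because $p_0>\tau^2$.

Rescale coordinate 0 by $\tau^{-2}$. The simplex has a nondegenerate limit, because $\lim y(Z)\le0$ differs from 1. The line through $x$ and $p$ tends to the vertical line over $(p_1,\dots,p_a)$.

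By (3), this line crosses the relative interiors of two facets transversally. One is spanned by the old corral. The other is obtained by replacing the vertex of type $\min Z$ with $u(Z)$. The same holds for small $\tau$. So exactly that vertex is deleted, and the remaining set is a corral by (3).

In total there are at least $(m+2)+(2^m-2)\ge2^m$ major cycles. ∎
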